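# Batchelor's law for passive scalars in stochastic Navier–Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a stationary solution of the stochastic Navier–Stokes equations on $\mathbb T^2$, or of their hyperviscous version on $\mathbb T^3$, we consider a randomly forced passive scalar $g$ with diffusivity $\kappa$. We determine the asymptotic variance in every shell $N\le|k|<LN$, uniformly in $\kappa$. In the convective range it is $(\chi/\lambda)\log L$, where $\chi$ is the injection rate and $-\lambda$ the smallest Lyapunov exponent of the flow. If the noise driving the fluid is smooth enough, we also obtain Batchelor's law for individual modes: $|k|^d\,\mathbb E|\hat g(k)|^2$ is asymptotic to a positive continuous function of $\kappa|k|^2$ and $k/|k|$. The proof treats advection as an asymptotically linear system on wave vectors and uses Markov renewal theory.

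## 1 Introduction

Let $(u_t)_{t\in\mathbb R}$ be a stationary, divergence-free random velocity field on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, which carries normalized Lebesgue measure. Let $b\ne0$ be a smooth real function of mean zero and $\beta$ an independent Brownian motion. A passive scalar with diffusivity $\kappa\in[0,1]$ solves
$$dg=(-u_t\cdot\nabla g+\kappa\Delta g)\,dt+b\,d\beta .$$
Write $T_t=T_t^\kappa$ for the solution operator of the unforced equation from time $0$ to time $t$. By Duhamel's formula and the Itô isometry, the stationary solution $g^\kappa$ has the power spectrum
$$\mathcal E_\kappa(k):=\mathbb E|\hat g^\kappa(k)|^2=\int_0^\infty\mathbb E|\widehat{T_tb}(k)|^2\,dt,\qquad k\in\mathbb Z^d\setminus\{0\}. \tag{1}$$
Variance is injected at rate $\chi:=\|b\|^2$, where $\|\cdot\|$ is the $L^2$ norm. Batchelor [3] predicted that, for smooth $u$, the spectrum is of order $\chi|k|^{-d}$ when $1\ll|k|\ll\kappa^{-1/2}$. For solutions $u$ of the stochastic Navier–Stokes equations, our aim is to find

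- the asymptotic mass of each shell, including the constant and the dissipative cutoff,
- the asymptotic mass of each single mode.

The closest earlier work is by Bedrossian, Blumenthal and Punshon-Smith [7]. For the same velocity fields, they proved the cumulative law $\sum_{|k|\le N}\mathcal E_\kappa(k)\asymp\chi\log N$ for $N_0\le N\le\kappa^{-1/2}$. This does not determine the mass of a given shell or mode. Cooperman and Rowan [9] later obtained lower bounds on annuli of constant width for a broad class of velocity fields. As far as we know, sharp upper bounds for single shells or modes, and the existence of Batchelor's constant, have remained open for Navier–Stokes flows.

On the physical side, Kraichnan [13] solved the case of a strain that is white in time. Antonsen, Fan, Ott and Garcia-Lopez [2] computed spectra by following wave packets along rays, and our limit formula is the one this picture suggests. The action of a random flow on wave vectors was used rigorously in [8] to prove mixing.

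Our method is taken from the work of Alsmeyer, Brofferio and Buraczewski [1] on asymptotically linear iterated function systems, which builds on Kesten [12] and Goldie [10]. They compare a recursion with the homogeneous system that approximates it at infinity. The latter splits into a direction and a logarithmic radius, which form a Markov random walk. Renewal theory then gives the tail of the stationary law, and positivity of the constants is proved separately.

We regard $\mathcal E_\kappa$ as such a stationary law, since advection moves high wave vectors linearly up to an error of lower order. Two new difficulties arise. Fourier modes interfere, so the pathwise comparison in [1] must be replaced by a comparison of phase-space distributions. Moreover, renewal theory only sees averages over many modes, so a local estimate is needed to reach a single one.

## 2 Basic assumptions and main results

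Let $d\in\{2,3\}$. The velocity has mean zero, is divergence-free and solves
$$du+(Au+\mathcal N(u,u))\,dt=\sum_m q_me_m\,d\beta^m. \tag{2}$$
Here $\mathcal N(u,v)$ is the Leray projection of $u\cdot\nabla v$. We take $A=-c_1\Delta$ if $d=2$ and $A=-c_1\Delta+c_2\Delta^2$ if $d=3$, with arbitrary $c_1,c_2>0$. The $\beta^m$ are independent Brownian motions.

A *mode* is a pair $m=(n,i)$ with $n\in\mathbb Z^d\setminus\{0\}$ and $1\le i<d$. The field $e_m$ equals $\gamma_{n,i}\sin(n\cdot x)$ for one member of each pair $\pm n$ and $\gamma_{n,i}\cos(n\cdot x)$ for the other, where $(\gamma_{n,i})_i$ is an orthonormal basis of $n^\perp$. As in [7], we assume
$$q_m=q_n,\qquad |q_n|\asymp|n|^{-\alpha},\qquad\alpha>5d/2 .$$
Fix $\sigma\in(\alpha-2(d-1),\alpha-d/2)$ with $\sigma>3+d/2$. If $\alpha>2d+3$, we also require $\sigma>3+3d/2$. Let $H$ be the space of mean-zero, divergence-free fields in $H^\sigma$.

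The linear system associated with advection is
$$\dot x_t=u_t(x_t),\qquad\dot\xi_t=-Du_t(x_t)^\top\xi_t,\qquad\xi_t\in\mathbb R^d_*:=\mathbb R^d\setminus\{0\}. \tag{3}$$
Let $\omega_t\in\mathbb P^{d-1}$ be the direction of $\xi_t$. Then $z_t=(u_t,x_t,\omega_t)$ is a Markov process on $\mathcal Z=H\times\mathbb T^d\times\mathbb P^{d-1}$, and
$$S_t:=\log\frac{|\xi_t|}{|\xi_0|}=\int_0^th(z_r)\,dr,\qquad h(u,x,\omega):=-\omega\cdot Du(x)\omega .$$
Thus $(z_n,S_n)_{n\ge0}$ is a Markov random walk. Also $|S_t|\le\Gamma_t:=\int_0^t\|\nabla u_r\|_\infty dr$.

We use the following known facts.

**(F1)** [4, 14] Equation (2) defines a Markov process with continuous paths in $H$ and a unique stationary law $\mu$. Its law $\mathbb P_u$ on $C([0,1];H)$ depends continuously on the initial value $u$. The support of $\mathbb P_0$ contains every smooth solution started at $0$ with a deterministic smooth force acting on finitely many modes.

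**(F2)** [5] Fix $\sigma'\in(\sigma,\alpha-d/2)$ and $\ell\ge0$; we take $\ell=400$. Put
$$V(u)=(1+\|u\|^2_{H^{\sigma'}})^\ell e^{\eta\|u\|_*^2}\in[1,\infty],$$
where $\|u\|_*=\|\operatorname{curl}u\|$ if $d=2$ and $\|u\|_*=\|u\|$ if $d=3$. For small $\eta,\gamma>0$ and all $c>0$,
$$\mathbb E_u\Big[\exp\Big(c\int_0^1\|u_t\|_{H^{11/4}}dt\Big)\sup_{t\le1}V(u_t)^{e^{\gamma t}}\Big]\le C_cV(u).$$

**(F3)** [4] The process $(z_t)$ is strong Feller. It has a unique stationary law $\nu$, whose support contains $\{0\}\times\mathbb T^d\times\mathbb P^{d-1}$. The top Lyapunov exponent of the Lagrangian flow is positive.

**(F4)** [6] If $u_0$ has law $\mu$, then $\mathbb E\|T^\kappa_tb\|^2_{H^{-1}}\le Ce^{-ct}$, with $C,c>0$ independent of $\kappa\in[0,1]$.

The sublevel sets of $V$ are compact in $H$. By (F2) and Jensen's inequality, with $\vartheta:=e^{-\gamma}<1$,
$$\mathbb E_u\big[e^{c\Gamma_1}V(u_1)\big]\le C_cV(u)^\vartheta,\qquad\sup_{t\le1}\mathbb E_uV(u_t)\le CV(u). \tag{4}$$
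In particular $\mu(V)<\infty$.

Put $\lambda:=\nu(h)$. Lemma 4.2 shows that $\lambda>0$ and that $-\lambda$ is the smallest Lyapunov exponent of the flow. For $d=2$, therefore, $\lambda$ is the top exponent. Using the two-sided stationary version of $(z_t)$, define
$$Y:=\int_{-\infty}^0e^{2S_t}\,dt .$$
By the ergodic theorem, $0<Y<\infty$ a.s.

**Theorem 2.1.** *For every $L>1$,*
$$\lim_{N\to\infty}\ \sup_{\kappa\in[0,1]}\bigg|\sum_{N\le|k|<LN}\mathcal E_\kappa(k)-\frac\chi\lambda\int_N^{LN}\mathbb E\big[e^{-2\kappa r^2Y}\big]\frac{dr}r\bigg|=0 .$$
*In particular, the sum tends to $(\chi/\lambda)\log L$ if $N\to\infty$ and $\kappa N^2\to0$.*

The energy identity gives
$$2\kappa\sum_k|k|^2\mathcal E_\kappa(k)\le\chi. \tag{5}$$
Summing Theorem 2.1 over dyadic shells and using (5) for $|k|>\kappa^{-1/2}$, we obtain $\mathbb E\|g^\kappa\|^2\sim\frac{\chi}{2\lambda}\log\frac1\kappa$ as $\kappa\to0$. Note also that a constant stretching rate would give $Y=1/(2\lambda)$, and hence Batchelor's Gaussian cutoff $e^{-\kappa r^2/\lambda}$.

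**Theorem 2.2.** *Suppose $\alpha>2d+3$. There is a continuous function $\Phi:[0,\infty)\times\mathbb S^{d-1}\to(0,\infty)$ such that, for every $\rho_0<\infty$,*
$$\mathcal E_\kappa(k)=\frac{\Phi(\kappa|k|^2,k/|k|)+o(1)}{|k|^d}\qquad\text{as }|k|\to\infty,$$
*uniformly over $\kappa\in[0,1]$ with $\kappa|k|^2\le\rho_0$. The function $\Phi$ is even in its second argument. For even continuous $\varphi$, with $d\omega$ denoting surface measure,*
$$\int_{\mathbb S^{d-1}}\varphi(\omega)\Phi(\rho,\omega)\,d\omega=\frac\chi\lambda\,\mathbb E\big[\varphi(\omega_0)e^{-2\rho Y}\big]. \tag{6}$$

Consequently, $\mathcal E_\kappa(k)\asymp|k|^{-d}$ for every $k$ with $N_0\le|k|\le\kappa^{-1/2}$, with constants independent of $\kappa$. Both theorems concern a fixed Reynolds number, and we obtain no rate of convergence.

### 2.1 Structure of the paper

Section 3 compares advection with the linear system (3). Section 4 classifies the invariant measures of the Markov random walk. The limits in Theorems 2.1 and 2.2 are established in Sections 5 and 6. Positivity of $\Phi$ needs a different argument, given in Section 7.

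## 3 Prerequisites

### 3.1 Localized norms and phase-space distributions

All scalars are real, square integrable and of mean zero. For $N>0$, put
$$w_N(k):=\Big(\frac{N^2}{|k|^2}+\frac{|k|^2}{N^2}\Big)^{-1},\qquad\|f\|_N^2:=\sum_kw_N(k)|\hat f(k)|^2 .$$
Minimizing mode by mode shows that
$$\|f\|_N^2=\inf_{f=f_1+f_2}\big(N^{-2}\|\nabla f_1\|^2+N^2\|f_2\|_{H^{-1}}^2\big). \tag{7}$$
The energy estimate gives $\|\nabla T_tf\|\le e^{\Gamma_t}\|\nabla f\|$. The same bound holds in $H^{-1}$ by duality. Hence
$$\|T_tf\|_N\le e^{\Gamma_t}\|f\|_N. \tag{8}$$
For nonzero lattice points $l$ and $l+p$, we have
$$w_N(l)\le(1+|p|)^2w_N(l+p). \tag{9}$$

Next we introduce a variant of the Husimi measure, cf. [15]. Fix an even, real, smooth function $c$ supported in the unit ball, with $c(0)\ne0$. For $N\ge1$, let $c_N(k)$ be the multiple of $c(k/\sqrt N)$ satisfying $\sum_kc_N(k)^2=1$. Define a positive measure on $\mathbb T^d\times\mathbb R_*^d$ by
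$$W_Nf(a):=\sum_{k\ne0}\int a(x,k/N)\Big|\sum_lc_N(l-k)\hat f(l)e^{il\cdot x}\Big|^2dx .$$
It is even in $\xi$. Its $\xi$-marginal is the measure $\sum_l|\hat f(l)|^2\delta_{l/N}$, spread over distances at most $N^{-1/2}$. Distinguishing the cases $K\le\sqrt N/2$ and $K>\sqrt N/2$, we get
$$W_Nf(\{1/K\le|\xi|\le K\})\le CK^4\|f\|_N^2\qquad(K\ge1). \tag{10}$$

### 3.2 Comparison with the linear system

Put $\|u\|_X:=\sum_n|n|^3|\hat u(n)|\le C\|u\|_H$ and $\mathcal L_ua:=u\cdot\nabla_xa-(Du^\top\xi)\cdot\nabla_\xi a$. For $a=e^{ip\cdot x}\psi(\xi)$ with $p\in\mathbb Z^d$ and $\psi\in C_c^\infty(\mathbb R^d)$, define
$$Q_Nf(a):=\sum_l\psi(l/N)\hat f(l)\overline{\hat f(l+p)} .$$

**Lemma 3.1.** *The following hold for all large $N$.*

*(a) If $\psi$ vanishes near $0$, then $|W_Nf(a)-Q_Nf(a)|\le C_\psi(1+|p|)^2N^{-1/2}\|f\|_N^2$.*

*(b) Suppose that $\psi$ vanishes near $0$, or that $p=0$ and $\psi$ is constant near $0$. Then $f_t=T_tf$ satisfies*
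$$\frac d{dt}Q_Nf_t(a)=W_Nf_t(\mathcal L_{u_t}a)-\kappa\sum_l(|l|^2+|l+p|^2)\psi(l/N)\hat f_t(l)\overline{\hat f_t(l+p)}+r_t,$$
*where $|r_t|\le C_aN^{-1/2}\|u_t\|_X\|f_t\|_N^2$.*

*Proof.* (a) The expression for $W_Nf(a)$ is that for $Q_Nf(a)$ with $\psi(l/N)$ replaced by
$$\sum_kc_N(l-k)c_N(l+p-k)\psi(k/N).$$
Since $\|c_N(\cdot+p)-c_N\|_{\ell^2}\le C|p|N^{-1/2}$, the two coefficients differ by $O((1+|p|)N^{-1/2})$. Both vanish unless $|l|\asymp N$. Now use (9) and Cauchy–Schwarz.

(b) We drop the time index. As $\hat u(n)\cdot n=0$, advection contributes
$$\sum_{n,l}\Big[i(\hat u(n)\cdot p)\psi\big(\tfrac lN\big)-i(\hat u(n)\cdot l)\Big(\psi\big(\tfrac{l+n}N\big)-\psi\big(\tfrac lN\big)\Big)\Big]\hat f(l)\overline{\hat f(l+p+n)} .$$
If the difference of $\psi$ is replaced by $N^{-1}n\cdot\nabla\psi(l/N)$, this becomes $Q_N$ applied to the Fourier series of $\mathcal L_ua$. By (a), the result differs from $W_Nf(\mathcal L_ua)$ by an admissible error. It remains to estimate
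$$R(n,l):=(\hat u(n)\cdot l)\Big[\psi\big(\tfrac{l+n}N\big)-\psi\big(\tfrac lN\big)-\tfrac nN\cdot\nabla\psi\big(\tfrac lN\big)\Big].$$
We claim that
$$|R(n,l)|\le CN^{-1}|n|^2|\hat u(n)|\sqrt{w_N(l)w_N(l+n)}. \tag{11}$$
Choose $K$ such that $\psi$ is constant on $\{|\xi|\le1/K\}$ and zero on $\{|\xi|\ge K\}$, and suppose $R(n,l)\ne0$. If $|n|\le N/(2K)$, then $|l|\asymp|l+n|\asymp N$, and (11) is Taylor's formula.

Otherwise, let $l_-$ and $l_+$ be the shorter and the longer of $l$ and $l+n$. Then $|l_-|\le KN$ and $N/K\le|l_+|\le C|n|$. So the square root in (11) is at least $c|l_-|/|n|$. Also $\hat u(n)\cdot l=\hat u(n)\cdot l_-$, which gives $|R|\le C|\hat u(n)||l_-||n|/N$. This proves (11). Finally, sum (11) using (9) and Cauchy–Schwarz. ∎

For a path $u\in C([0,1];H)$ and $\rho\ge0$, let $(x_t,\xi_t)$ solve (3) with initial value $(x,\xi)$, and set
$$a^u(x,\xi):=a(x_1,\xi_1)\exp\Big(-2\rho\int_0^1|\xi_t|^2dt\Big).$$

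**Lemma 3.2.** *Let $N\to\infty$ and $\kappa N^2\to\rho<\infty$, and let $a\in C_c(\mathbb T^d\times\mathbb R_*^d)$. Then*
$$\sup_{\|f\|_N\le1}|W_N(T_1f)(a)-W_Nf(a^u)|\to0,$$
*uniformly for $u$ in compact subsets of $C([0,1];H)$. The supremum is always at most $C_ae^{4\Gamma_1}$.*

*Proof.* The last assertion follows from (8) and (10). For the first, take paths $u^j\to u$ and functions $f_j$ with $\|f_j\|_{N_j}\le1$. Put $W^j_t:=W_{N_j}(T_tf_j)$, where $T_t$ is driven by $u^j$. By (8) and (10), these measures are bounded on compact sets, uniformly in $j$ and $t$.

For $a=e^{ip\cdot x}\psi$ with $\psi\in C_c^\infty(\mathbb R^d_*)$, Lemma 3.1 gives, uniformly in $t$,
$$W_t^j(a)-W_0^j(a)=\int_0^tW_r^j\big(\mathcal L_{u_r}a-2\rho|\xi|^2a\big)\,dr+o(1).$$
By Arzelà–Ascoli, a subsequence converges vaguely for every $t$. The limit $W_t$ solves this equation without the error term. By density, it does so for all $a\in C^1_c$.

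The vector field in (3) is $C^1$. We may therefore test against the solution of the backward equation, which is $C^1$ and compactly supported. This gives $W_1(a)=W_0(a^u)$, first for $a\in C_c^1$ and then for $a\in C_c$. Finally, $a^{u^j}\to a^u$ uniformly, with supports in a fixed compact set. ∎

## 4 Transfer operators

### 4.1 The Fourier transform of the walk

Let $\mathcal B$ be the Banach space of Borel functions $\psi$ on $\mathcal Z_0:=\{z:V(u)<\infty\}$ with norm $\sup|\psi|/V$. For $\theta\in\mathbb R$, put
$$P^\theta\psi(z):=\mathbb E_z\big[e^{i\theta S_1}\psi(z_1)\big],\qquad P:=P^0 .$$
By (4), $\theta\mapsto P^\theta$ is a smooth family of bounded operators on $\mathcal B$, and $PV\le V/2+C_0$. The use of such operators in renewal theory is classical, see [11].

**Lemma 4.1.** *(a) The operator $(P^\theta)^2$ is compact.*

*(b) The only $P$-invariant probability measure that integrates $V$ is $\nu$.*

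*(c) The kernel of $I-P$ consists of the constants. For $\theta\ne0$, the operator $I-P^\theta$ is invertible.*

*Proof.* (a) Let $|\psi|\le1$ and put $\psi_\varepsilon(z):=\mathbb E_z[e^{i\theta S_{1-\varepsilon}}\psi(z_{1-\varepsilon})]$. Then
$$|P^\theta\psi(z)-\mathbb E_z\psi_\varepsilon(z_\varepsilon)|\le\mathbb E_z\min(2,|\theta|\Gamma_\varepsilon).$$
By (F1), the right side tends to $0$ as $\varepsilon\to0$, uniformly on compact sets. A product of two strong Feller kernels is continuous in total variation [16, Ch. 1]. Hence the functions $P^\theta\psi$ with $|\psi|\le1$ are equicontinuous on compact subsets of $\mathcal Z$.

With $\mathbf 1_R:=\mathbf 1_{\{V\le R\}}$, it follows that $\mathbf 1_RP^\theta\mathbf 1_RP^\theta$ is compact on $\mathcal B$. By (4), it differs from $(P^\theta)^2$ by $O(R^{\vartheta-1})$ in norm.

(b) By (a), the invariant laws that integrate $V$ span a finite-dimensional space. So only finitely many of them are ergodic. The semigroup of $(z_t)$ permutes these, and it does so continuously in $t$. It therefore fixes each of them, and (F3) applies.

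(c) By (a), $I-P^\theta$ is Fredholm of index zero. Suppose $P^\theta\psi=\psi\ne0$. Then $|\psi|\le P^n|\psi|\le C(2^{-n}V+2C_0)$, so $\psi$ is bounded. By the proof of (a), $\psi$ extends continuously to $\mathcal Z$.

The Cesàro averages of $P^n(z,\cdot)$ are tight, and they converge to $\nu$ by (b). For $\theta=0$, this shows that $\psi$ is constant. In general it gives $|\psi|\le\nu(|\psi|)$. After normalization, $|\psi|\le1$ with equality on the support of $\nu$.

Let $z_*=(0,0,\omega_*)$, where $\omega_*$ is the direction of $(1,-1)$; if $d=3$, append a zero coordinate here and in $U$ below. Since $|\psi(z_*)|=1$, we have
$$e^{i\theta S_1}\psi(z_1)=\psi(z_*)\qquad\mathbb P_{z_*}\text{-a.s.}$$
By continuity, this holds for every velocity path in the support of $\mathbb P_0$.

The field $U=(\sin x_2,\sin x_1)$ is an eigenfunction of $A$ with $\mathcal N(U,U)=0$. By (F1), the support thus contains $u_t=v(t)U$ for every smooth $v$ with $v(0)=v(1)=0$. Along this path $z_1=z_*$ and $S_1=\int_0^1v$. As the integral is arbitrary, $\theta=0$. ∎

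### 4.2 Renewal theorems

**Lemma 4.2.** *The number $-\lambda$ is the smallest Lyapunov exponent of the flow, and $\lambda>0$. Moreover,*
$$\sup_{a\in\mathbb R}\sum_{n\ge0}\mathbb E_z\big[V(u_n)\mathbf 1_{\{a\le S_n\le a+1\}}\big]\le CV(u). \tag{12}$$

*Proof.* By Lemma 4.1, the range of $I-P$ is the kernel of $\nu$. So there is $G\in\mathcal B$ with $G-PG=\mathbb E_\cdot S_1-\lambda$. By (4), $|G|\le CV^\vartheta$.

The martingale $S_n-n\lambda+G(z_n)$ has increments bounded in $L^{1/\vartheta}$, and $G(z_n)$ is bounded in the same space. Hence $S_n/n\to\lambda$ a.s. for every initial point in $\mathcal Z_0$. Taking $d$ independent initial directions, we see that $\lambda$ is the top exponent of the inverse transposed derivative of the flow. The exponents of the flow sum to zero, so (F3) gives $\lambda>0$.

Put $K:=\lambda/C_0$ and $F:=1-\varepsilon G+K\varepsilon V$. For small $\varepsilon>0$, this function is positive. By (4),
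$$\mathbb E_z\big[e^{-\varepsilon S_1}F(z_1)\big]=F-\varepsilon\lambda+K\varepsilon(PV-V)+O(\varepsilon^2V)\le F-K\varepsilon V/4 .$$
Iterating yields $\sum_n\mathbb E_ze^{-\varepsilon S_n}\le CV(u)$. Apply the strong Markov property at the first visit to $\{V\le R\}\times[a,a+1]$. We obtain
$$\sum_n\mathbb P_z\big(V(u_n)\le R,\ a\le S_n\le a+1\big)\le C_R\qquad\text{for all }z,a. \tag{13}$$

Finally, choose $R$ such that $\mathbb E_u[e^{\Gamma_1}V(u_1)]\le V(u)/2+C\mathbf 1_R(u)$. Put $I_j:=\sum_{n<j}\mathbb E_z[V(u_n)e^{-|S_n-a|}]$. The Markov property and (13) give $I_j\le V(u)+I_j/2+C$. This implies (12). ∎

We identify $\xi=\pm e^s\omega$ with $(\omega,s)$, and define kernels on $\mathcal Z\times\mathbb R$ by
$$\mathbf P_\rho\varphi(z,s):=\mathbb E_z\Big[\varphi(z_1,s+S_1)\exp\Big(-2\rho e^{2s}\int_0^1e^{2S_t}dt\Big)\Big].$$
By stationarity, $(\nu\otimes ds)\mathbf P_\rho^n$ decreases, as $n\to\infty$, to the measure
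$$\mathfrak m_\rho(\varphi):=\int_{\mathbb R}\mathbb E\big[\varphi(z_0,s)\exp(-2\rho e^{2s}Y)\big]ds .$$
A measure $\mathfrak m$ is called *$V$-bounded* if $\sup_a\mathfrak m(V\mathbf 1_{\{a\le s\le a+1\}})<\infty$.

**Proposition 4.3.** *Let $\mathfrak m$ be positive and $V$-bounded, with $\mathfrak m\mathbf P_\rho=\mathfrak m$. If $\rho>0$, assume also $\mathfrak m(e^{2s})<\infty$. Then $\mathfrak m$ is a multiple of $\mathfrak m_\rho$.*

*Proof.* *Case 1: $\rho=0$.* Let $\psi$ be bounded and Borel, and let $\phi\in C_c^\infty(\mathbb R\setminus\{0\})$. Put
$$\varphi(z,s):=\int\phi(\theta)e^{i\theta s}\big[(I-P^\theta)^{-1}\psi\big](z)\,d\theta .$$
Two integrations by parts show that $|\varphi|\le CV/(1+s^2)$, so $\varphi$ is $\mathfrak m$-integrable. Furthermore,
$$(\varphi-\mathbf P_0\varphi)(z,s)=\psi(z)\int\phi(\theta)e^{i\theta s}d\theta ,$$
and the left side has $\mathfrak m$-integral zero. Hence the measure $\int\psi(z)\,\mathfrak m(dz,ds)$ on $\mathbb R$ has Fourier transform supported in $\{0\}$. It thus has a polynomial density, which is constant by $V$-boundedness. So $\mathfrak m=\nu'\otimes ds$ with $\nu'P=\nu'$, and Lemma 4.1(b) applies.

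*Case 2: $\rho>0$.* Consider the positive measure $J:=\mathfrak m(\mathbf P_0-\mathbf P_\rho)$. By (4),
$$J(V)\le C\,\mathfrak m\big(V^\vartheta\min(1,e^{2s})\big)<\infty .$$
Indeed, Hölder's inequality gives $\mathfrak m(V^\vartheta\mathbf 1_{\{j\le s\le j+1\}})\le Ce^{-2j(1-\vartheta)}$ for $j\ge0$.

Since $\mathfrak m\mathbf P_0=\mathfrak m+J$, the measures $\mathfrak m\mathbf P_0^n$ increase to $\mathfrak m^*:=\mathfrak m+\sum_{j\ge0}J\mathbf P_0^j$. This measure is $\mathbf P_0$-invariant, and it is $V$-bounded by (12). By Case 1, $\mathfrak m^*=c\,\nu\otimes ds$. Finally,
$$0\le\mathfrak m^*\mathbf P_\rho^n-\mathfrak m\le\sum_{j\ge n}J\mathbf P_0^j .$$
The right side tends to zero on bounded ranges of $s$. Thus $\mathfrak m=c\,\mathfrak m_\rho$. ∎

## 5 Proof of Theorem 2.1

Let $u$ be stationary and $f_t:=T_t^\kappa b$. Define
$$D(\kappa):=\sup_{N>0}\sum_{N\le|k|<2N}\mathcal E_\kappa(k),\qquad M(\kappa,N):=\int_0^\infty\mathbb E\big[V(u_t)\|f_t\|_N^2\big]dt .$$

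**Lemma 5.1.** *For $\kappa\in(0,1]$, we have $D(\kappa)<\infty$ and $M(\kappa,N)\le C(1+D(\kappa))$, with $C$ independent of $\kappa$ and $N$.*

*Proof.* Both quantities are finite, because $\|f_t\|^2\le\chi e^{-2\kappa t}$. By (4), $\mathbb E_u[e^{2\Gamma_1}V(u_1)]\le V(u)/2+C$. The Markov property and (8) therefore give
$$M(\kappa,N)\le\chi\mu(V)+\tfrac12M(\kappa,N)+C\sum_kw_N(k)\mathcal E_\kappa(k).$$
The last sum is at most $CD(\kappa)$. ∎

The next proposition will be used twice: first to bound $D(\kappa)$, and then to identify the limit.

**Proposition 5.2.** *Let $N_j\to\infty$ and $\kappa_jN_j^2\to\rho<\infty$. Let $c_j\ge1$ satisfy $1/c_j\to\iota$ and $\sup_NM(\kappa_j,N)\le Cc_j$. Then, for all even $\varphi\in C_c(\mathbb R^d_*)$,*
$$\frac1{c_j}\sum_k\mathcal E_{\kappa_j}(k)\varphi(k/N_j)\ \longrightarrow\ \iota\,\frac\chi\lambda\int_0^\infty\mathbb E\big[\varphi(r\omega_0)e^{-2\rho r^2Y}\big]\frac{dr}r. \tag{14}$$

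*Proof.* We write $N,\kappa$ for $N_j,\kappa_j$. Define measures on $\mathcal Z\times\mathbb R$ by
$$\mathfrak m^j(\varphi):=\frac1{c_j}\int_0^\infty\mathbb E\big[W_Nf_t(\varphi(u_t,\cdot))\big]dt .$$
If $\varphi$ depends only on $\xi$, then $\mathfrak m^j(\varphi)$ differs from the left side of (14) by $o(1)$.

*Step 1: Compactness.* By (10),
$$\mathfrak m^j(V\mathbf 1_{\{|s|\le a\}})\le Ce^{4a}\qquad(a\ge0). \tag{15}$$
Since $V$ has compact sublevel sets, a subsequence converges to a measure $\mathfrak m$. Here convergence is tested on bounded continuous functions supported in a bounded range of $s$.

For fixed $a$ and large $j$, we have $\mathfrak m^j(V\mathbf 1_{\{|s-a|<1\}})\le CM(\kappa,e^aN)/c_j$. So $\mathfrak m$ is $V$-bounded. If $\rho>0$, then (5) gives $\mathfrak m(e^{2s})<\infty$.

*Step 2: Invariance.* Let $\varphi=F(u)a(x,\xi)$, where $F$ is bounded and continuous and $a\in C_c$ is even in $\xi$. By (8), the times $t\le1$ contribute $O(\|b\|_N^2)=o(1)$ to $\mathfrak m^j(\varphi)$. For the remaining times, use the Markov property one time unit earlier. This gives
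$$|\mathfrak m^j(\varphi)-\mathfrak m^j(\mathbf P_\rho\varphi)|\le o(1)+\frac C{c_j}\int_0^\infty\mathbb E\big[\epsilon_j(u_t)\|f_t\|_N^2\big]dt,$$
where $\epsilon_j(u)$ is the $\mathbb P_u$-expectation of the supremum in Lemma 3.2.

By (4), $\epsilon_j\le CV^\vartheta$. For $V(u)\le R$, the laws $\mathbb P_u$ are tight and $e^{4\Gamma_1}$ is uniformly integrable. So $\epsilon_j\to0$ uniformly on $\{V\le R\}$. Hence $\sup\epsilon_j/V\to0$, and the right side above tends to zero.

The function $\mathbf P_\rho\varphi$ is bounded and continuous. By (4) and Markov's inequality, $|\mathbf P_\rho\varphi|\le CVe^{-5|s|}$. In view of (15), we may pass to the limit and obtain $\mathfrak m\mathbf P_\rho=\mathfrak m$. Proposition 4.3 now shows that $\mathfrak m=c\,\mathfrak m_\rho$ for some $c\ge0$.

*Step 3: The constant.* Let $\Theta\in C_c^\infty(\mathbb R^d)$ be radial and equal to $1$ near $0$. Integrate Lemma 3.1(b), with $a=\Theta$, over $t\ge0$, take expectations and divide by $c_j$.

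We have $Q_Nb(\Theta)\to\chi$, and $\mathbb E\,Q_Nf_t(\Theta)\to0$ as $t\to\infty$ by (F4). The error term contributes $O(N^{-1/2})$. The function $\mathcal L_u\Theta$ is bounded by $CV^{1/2}$ and supported in a bounded range of $s$, so it is uniformly integrable. In the diffusion term, the region $|\xi|\le\varepsilon$ contributes $O(\varepsilon^2)$. Passing to the limit, we obtain the flux identity
$$\iota\chi=c\,\mathfrak m_\rho\big(-h\,\partial_s\Theta+2\rho e^{2s}\Theta\big).$$
Replace $\Theta(\xi)$ by $\Theta(e^a\xi)$ and let $a\to\infty$. By dominated convergence, the right side tends to $c\,\nu(h)=c\lambda$. Thus $c=\iota\chi/\lambda$ along every convergent subsequence. ∎

*Proof of Theorem 2.1.* Suppose that $c_j:=D(\kappa_j)\to\infty$ for some $\kappa_j\in(0,1]$. Choose $N_j$ such that the shell $N_j\le|k|<2N_j$ has mass at least $c_j/2$. By (F4), this mass is $O(N_j^2)$, so $N_j\to\infty$. By (5), $\kappa_jN_j^2\to0$.

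By Lemma 5.1, Proposition 5.2 applies with $\iota=0$. It shows that the mass of the shell is $o(c_j)$, a contradiction. Hence $D$ is bounded on $(0,1]$. Lemma 5.1, together with Fatou's lemma for $\kappa=0$, yields
$$\sup_{\kappa\in[0,1]}\ \sup_{N>0}M(\kappa,N)<\infty. \tag{16}$$

Now consider any sequence with $N\to\infty$ and $\kappa N^2\to\rho\in[0,\infty]$. If $\rho<\infty$, apply (14) with $c_j=1$, noting that the limit measure does not charge spheres. If $\rho=\infty$, both terms in the theorem tend to zero, by (5) and because $Y>0$. ∎

## 6 Proof of Theorem 2.2: existence of the limit

Assume $\alpha>2d+3$, so that $H\subset C^{d+3}$. We will show that $N^d\mathcal E_\kappa(k)$ is asymptotically equicontinuous as a function of $k/N$. In the spirit of Malliavin calculus, we integrate by parts in one Gaussian coordinate of the noise.

### 6.1 Dependence on the noise over a short time

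Consider a time interval of length $\tau$, shifted to $[0,\tau]$, and a set $\mathcal J$ of modes with $|n|_\infty=1$. Let $\zeta_m$ be the increment of $\beta^m$ over this interval, so that $\zeta_m$ is centered Gaussian with variance $\tau$. Splitting off the Brownian bridges, we write the stochastic convolution as
$$\int_0^te^{-(t-r)A}\sum_mq_me_m\,d\beta^m_r=\Psi_t+\sum_{m\in\mathcal J}\zeta_m\bar q_m(t)e_m,\qquad\bar q_m(t)=q_m\frac t\tau+O(\tau).$$
The centered Gaussian process $\Psi$ is independent of $\zeta=(\zeta_m)_{m\in\mathcal J}$. By Fernique's theorem, $\sup_t\|\Psi_t\|_H$ has Gaussian tails, uniformly in $\tau\le1$. For fixed $u_0$ and $\Psi$, write $u^{[\zeta]}$ for the solution of (2).

**Lemma 6.1.** *Let $\tau$ be small and $K:=\|u_0\|_H+\sup_t\|\Psi_t\|_H\le\tau^{-1/4}$. Then $\sup_t\|u_t^{[0]}\|_H\le2K$. For $|\zeta|_\infty\le1$, the map $\zeta\mapsto u^{[\zeta]}\in C([0,\tau];H)$ is smooth, and*
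$$u^{[\zeta]}=u^{[0]}+\sum_{m\in\mathcal J}\zeta_m\bar q_me_m+O(\tau^{1/4}).$$
*The same error bound holds for each derivative in $\zeta$.*

*Proof.* Since $H^\sigma$ is an algebra, $\|e^{-tA}\mathcal N(u,v)\|_H\le Ct^{-1/2}\|u\|_H\|v\|_H$. So the bilinear term in the mild form of (2) has norm $O(\tau^{1/2})$ on $C([0,\tau];H)$. On a ball of radius $C\tau^{-1/4}$, the mild equation is therefore a contraction with constant $O(\tau^{1/4})$.

This remains true for complex $\zeta$ with $|\zeta|_\infty\le2$, and the fixed point is holomorphic in $\zeta$. The bound on $u^{[0]}$ follows in the same way on the ball of radius $2K$. Subtracting the equations for $\zeta$ and $0$ gives the expansion, and Cauchy's estimates give its derivatives. ∎

### 6.2 A two-point estimate

Let $X_t(x)$ solve $dX=u_t(X)dt+\sqrt{2\kappa}\,dB$ with $X_0=x$, where $B$ is an independent Brownian motion. Define $X'_t$ in the same way, with the same $u$ and an independent copy $B'$. These flows preserve volume, and
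$$\widehat{T_1f}(k)=\mathbb E_B\int f(x)e^{-ik\cdot X_1(x)}dx. \tag{17}$$
From now on, $N/2\le|k|\le2N$ and $\kappa N^2\le\rho_0$. Constants may depend on $\rho_0$, and $\mathbb E_u$ includes the average over $B$ and $B'$.

**Lemma 6.2.** *Let $a$ be $1$, or an entry of $DX_1(x)$ or of its inverse. Let $a'$ be defined likewise from $DX'_1(y)$. Then*
$$\big|\mathbb E_u\big[aa'e^{-ik\cdot(X_1(x)-X_1'(y))}\big]\big|\le CV(u)\big(1+N\operatorname{dist}(x,y)\big)^{-d-1/2}.$$

*Proof.* Put $R:=N\operatorname{dist}(x,y)$. Since $|aa'|\le e^{2\Gamma_1}$, we may assume by (4) that $R$ is large. Let $\varepsilon=1/25$ and $\tau=R^{-\varepsilon}$. Let $x_0,y_0$ be the positions of the two particles at time $1-\tau$. We lift them to $\mathbb R^d$ so that $\delta:=|x_0-y_0|$ is their distance on the torus.

*Step 1: Choice of a mode.* Among the vectors $n$ with $|n|_\infty=1$, at most one pair $\pm n$ lies within $15^\circ$ of the line $\mathbb Rk$. The others generate $\mathbb Z^d$, so one of them satisfies $|e^{in\cdot x_0}-e^{in\cdot y_0}|\ge c\delta$. Hence there is a mode $m$ with $|n|_\infty=1$ and
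$$|k\cdot(e_m(x_0)-e_m(y_0))|\ge cN\delta. \tag{18}$$
We choose it as a measurable function of $(x_0,y_0)$, so that it is independent of the velocity noise after time $1-\tau$. We use Section 6.1 on $[1-\tau,1]$ with $\mathcal J=\{m\}$.

*Step 2: A good event.* Let $\mathcal G$ be the event
$$e^{\Gamma_{1-\tau}}\le R^\varepsilon,\qquad\|u_{1-\tau}\|_H+\sup_t\|\Psi_t\|_H\le\tau^{-1/4},\qquad\sqrt{2\kappa}\sup_{t\le1}(|B_t|+|B'_t|)\le R^\varepsilon/N .$$
It does not involve $\zeta$. By (4), the choice $\ell=400$ and Gaussian tail bounds,
$$\mathbb P_u\big(\mathcal G^c\cup\{|\zeta|>\tfrac12\}\big)\le CV(u)R^{-8}.$$
By Cauchy–Schwarz, this exceptional event contributes at most $CV(u)R^{-4}$. So we may insert $\mathbf 1_{\mathcal G}$ and a smooth cutoff in $\zeta$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$.

On $\mathcal G$, Gronwall's inequality backwards in time gives $R/N\le R^\varepsilon(\delta+2R^\varepsilon/N)$. Hence $N\delta\ge R^{1-\varepsilon}/2$, and the Brownian displacements are $o(\delta)$. Here and below, $o(\cdot)$ refers to $R\to\infty$ and is uniform on $\mathcal G$.

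*Step 3: The phase.* Condition on everything except $\zeta$, and shift the last interval to $[0,\tau]$. For $v\in[0,1]$, let $X^v$ be the trajectory in the field $u^{[\zeta]}$ that starts at $y_0+v(x_0-y_0)$ and is driven by the increments of $vB+(1-v)B'$.

By Lemma 6.1, the field is $O(\tau^{-1/4})$ in $C^{d+3}$, and its $\zeta$-derivatives are $O(1)$. Gronwall's inequality gives
$$X_t^v=y_0+v(x_0-y_0)+o(1),\qquad\partial_vX_t^v=x_0-y_0+o(\delta).$$
Differentiate the equation $j$ times in $\zeta$. Each resulting term contains either a $\zeta$-derivative of the field or a $\zeta$-derivative of $X^v$. Since $\tau\cdot\tau^{-1/4}\to0$, induction gives
$$\partial_\zeta^jX_t^v=O(\tau),\qquad\partial_v\partial_\zeta^jX^v_t=O(\tau\delta)\qquad(1\le j\le d+2).$$
For $j=1$, the same equation shows that
$$\partial_v\partial_\zeta X^v_\tau=\int_0^\tau\bar q_m(t)\,De_m\big(y_0+v(x_0-y_0)\big)(x_0-y_0)\,dt+o(\tau\delta).$$
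Integrate over $v$. The phase $\phi(\zeta):=k\cdot(X^1_\tau-X^0_\tau)$ then satisfies
$$\phi'(\zeta)=\tfrac12q_m\tau\,k\cdot(e_m(x_0)-e_m(y_0))+o(N\tau\delta).$$
With (18), we conclude that $|\phi'|\ge cN\tau\delta$ and $|\phi^{(j)}|\le CN\tau\delta$ for $1\le j\le d+2$.

*Step 4: Integration by parts.* The matrix $DX_1$ is a product of two factors. The one from $[0,1-\tau]$ does not depend on $\zeta$, and both it and its inverse are bounded by $R^\varepsilon$. The one from the last interval, and its inverse, have bounded $\zeta$-derivatives up to order $d+1$. So $aa'$ and these derivatives are $O(R^{2\varepsilon})$.

The $j$th derivative of the density of $\zeta$ has $L^1$ norm $O(\tau^{-j/2})$. After $d+1$ integrations by parts, the conditional expectation is therefore at most
$$CR^{2\varepsilon}(N\delta\tau^{3/2})^{-d-1}\le CR^{2\varepsilon-(d+1)(1-5\varepsilon/2)}\le CR^{-d-1/2}. \qquad ∎$$

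### 6.3 From shells to modes

Consider the nonnegative quadratic forms $\mathcal Q_k(u,f):=N^d\,\mathbb E_u|\widehat{T_1f}(k)|^2$. Besides (17), we have
$$ik\,\widehat{T_1f}(k)=\mathbb E_B\int DX_1^{-\top}\nabla f\;e^{-ik\cdot X_1}dx,\qquad\widehat{T_1\operatorname{div}F}(k)=\mathbb E_B\int iF\cdot DX_1^\top k\;e^{-ik\cdot X_1}dx .$$
Square these identities, and apply Lemma 6.2 and Schur's test. This bounds $\mathcal Q_k(u,f)$ both by $CV(u)N^{-2}\|\nabla f\|^2$ and by $CV(u)N^2\|f\|^2_{H^{-1}}$. By (7),
$$\mathcal Q_k(u,f)\le CV(u)\|f\|_N^2. \tag{19}$$

Let $k'$ lie in the same annulus as $k$. By Gronwall's inequality and (4),
$$\mathbb E_u\operatorname{dist}(X_1(x),X'_1(y))\le CV(u)\big(\operatorname{dist}(x,y)+1/N\big).$$
Multiplied by $|k-k'|$, this bounds the difference between the kernels for $k$ and $k'$ obtained by squaring (17). Combining it with Lemma 6.2 and Schur's test, we get
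$$|\mathcal Q_k(u,f)-\mathcal Q_{k'}(u,f)|\le CV(u)\,\varpi(|k-k'|/N)\,\|f\|^2, \tag{20}$$
where
$$\varpi(r):=\int_{\mathbb R^d}\min\big((1+|y|)^{-d-1/2},\,r(1+|y|)\big)dy\ \longrightarrow\ 0\qquad(r\to0).$$

For $t\le1$, the energy estimate gives $\|f_t\|_{H^2}\le Ce^{2\Gamma_1}\big(1+\int_0^1\|u_r\|_{C^2}dr\big)$, which is square integrable. Hence (1) and the Markov property yield
$$N^d\mathcal E_\kappa(k)=\int_0^\infty\mathbb E\,\mathcal Q_k(u_t,f_t)\,dt+O(N^{d-4}).$$
By (16) and (19), this is bounded.

Given $L>1$, write $f_t=f_t'+f_t''$, where $f'_t$ contains the frequencies in $[N/L,LN]$. Then $\|f'_t\|^2\le2L^2\|f_t\|_N^2$. Applying (16) on dyadic shells gives
$$\int_0^\infty\mathbb E\big[V(u_t)\|f_t''\|_N^2\big]dt\le CL^{-2}.$$
Use (20) for $f_t'$, and (19) with Cauchy–Schwarz for the remaining terms. We arrive at
$$N^d|\mathcal E_\kappa(k)-\mathcal E_\kappa(k')|\le C\big(L^2\varpi(|k-k'|/N)+L^{-1}+N^{-1}\big). \tag{21}$$

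Now let $N_j=|k_j|\to\infty$, $k_j/N_j\to\omega$ and $\kappa_jN_j^2\to\rho<\infty$. By (21) and Arzelà–Ascoli, the functions $\xi\mapsto N_j^d\mathcal E_{\kappa_j}(N_j\xi)$ on the rescaled lattices have subsequences converging uniformly on $\{\frac12\le|\xi|\le2\}$ to continuous limits. By (14), every such limit is a density of the measure on the right side of (14), with $\iota=1$. So the limit is unique and depends only on $\rho$. Call it $F_\rho$, and put $\Phi(\rho,\omega):=F_\rho(\omega)$.

We have shown that $|k_j|^d\mathcal E_{\kappa_j}(k_j)\to\Phi(\rho,\omega)$ along every such sequence. Each pair $(\rho,\omega)$ is reached by some sequence. A diagonal argument therefore shows that $\Phi$ is continuous and that the convergence is uniform as claimed.

Finally, (14) in polar coordinates reads
$$r^d\int\varphi(\omega)F_\rho(r\omega)\,d\omega=\frac\chi\lambda\,\mathbb E\big[\varphi(\omega_0)e^{-2\rho r^2Y}\big]\qquad\text{for a.e. }r\in(\tfrac12,2).$$
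Both sides are continuous in $r$, and $r=1$ gives (6). ∎

## 7 Positivity of the limit

The following proposition completes the proof of Theorem 2.2.

**Proposition 7.1.** *We have $\Phi(\rho,\omega)>0$ for all $\rho\ge0$ and $\omega\in\mathbb S^{d-1}$.*

*Proof.* Fix $x\in\mathbb T^d$ and consider the stationary process. Use Section 6.1 on $[0,\tau]$, with $\mathcal J$ the set of all modes with $|n|_\infty=1$. Let $\mathcal G$ be the event
$$\|u_0\|_H+\sup_t\|\Psi_t\|_H\le\tau,\qquad\operatorname{dist}(x_0,x)\le\tau,\qquad\operatorname{dist}(\omega_0,\omega)\le\tau^2,\qquad Y\le y .$$
It is independent of $\zeta$. By (F3), $(0,x,\omega)$ lies in the support of $\nu$. The process $\Psi$ is centered Gaussian and independent of the past. Hence $\mathbb P(\mathcal G)>0$ for each $\tau$, provided $y$ is large.

Use the affine chart of $\mathbb P^{d-1}$ centered at $\omega$, with values in $\omega^\perp$. By Lemma 6.1 and (3), the map $\zeta\mapsto\omega_\tau/\tau$ converges in $C^1(\{|\zeta|_\infty\le1\})$ as $\tau\to0$, uniformly on $\mathcal G$. Its limit is the linear map
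$$\zeta\mapsto-\tfrac12\,\Pi_{\omega^\perp}\sum_{m\in\mathcal J}\zeta_mq_m\,De_m(x)^\top\omega .$$
The vector $De_m(x)^\top\omega$ equals $(\gamma_{n,i}\cdot\omega)\,n$ times $\cos(n\cdot x)$ or $-\sin(n\cdot x)$, and both factors occur for each pair $\pm n$. The vectors $n$ with $|n|_\infty=1$ that are not parallel to $\omega$ span $\mathbb R^d$. So the linear map is onto $\omega^\perp$.

Fix a small $\tau$. The density of $\zeta$ is bounded below on $\{|\zeta|_\infty\le1\}$. By the inverse function theorem, the law of $\omega_\tau$ restricted to $\mathcal G\cap\{|\zeta|_\infty\le1\}$ dominates a positive multiple of surface measure near $\omega$. On this event, the shifted variable
$$\int_{-\infty}^\tau e^{2(S_t-S_\tau)}dt\le e^{2\Gamma_\tau}(y+\tau)$$
is bounded. By stationarity and (6), $\Phi(\rho,\cdot)$ is bounded below by a positive constant a.e. near $\omega$. Since $\Phi$ is continuous, $\Phi(\rho,\omega)>0$. ∎

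## References

1. G. Alsmeyer, S. Brofferio, D. Buraczewski. Asymptotically linear iterated function systems on the real line. *Ann. Appl. Probab.* 33 (2023), 161–199.
2. T. M. Antonsen, Z. Fan, E. Ott, E. Garcia-Lopez. The role of chaotic orbits in the determination of power spectra of passive scalars. *Phys. Fluids* 8 (1996).
3. G. K. Batchelor. Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1. *J. Fluid Mech.* 5 (1959).
4. J. Bedrossian, A. Blumenthal, S. Punshon-Smith. Lagrangian chaos and scalar advection in stochastic fluid mechanics. *J. Eur. Math. Soc.* 24 (2022).
5. J. Bedrossian, A. Blumenthal, S. Punshon-Smith. Almost-sure exponential mixing of passive scalars by the stochastic Navier–Stokes equations. *Ann. Probab.* 50 (2022).
6. J. Bedrossian, A. Blumenthal, S. Punshon-Smith. Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection–diffusion by stochastic Navier–Stokes. *Probab. Theory Related Fields* 179 (2021).
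7. J. Bedrossian, A. Blumenthal, S. Punshon-Smith. The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number. *Comm. Pure Appl. Math.* 75 (2022).
8. J. Bedrossian, P. Flynn, S. Punshon-Smith. Negative regularity mixing for random volume preserving diffeomorphisms. Preprint (2024).
9. W. Cooperman, K. Rowan. Fourier mass lower bounds for Batchelor-regime passive scalars. Preprint (2025).
10. C. M. Goldie. Implicit renewal theory and tails of solutions of random equations. *Ann. Appl. Probab.* 1 (1991).
11. Y. Guivarc'h, J. Hardy. Théorèmes limites pour une classe de chaînes de Markov et applications aux difféomorphismes d'Anosov. *Ann. Inst. H. Poincaré Probab. Statist.* 24 (1988).
12. H. Kesten. Random difference equations and renewal theory for products of random matrices. *Acta Math.* 131 (1973).
13. R. H. Kraichnan. Small-scale structure of a scalar field convected by turbulence. *Phys. Fluids* 11 (1968).
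14.S. Kuksin, A. Shirikyan. *Mathematics of Two-Dimensional Turbulence.* Cambridge University Press, 2012.
15. P.-L. Lions, T. Paul. Sur les mesures de Wigner. *Rev. Mat. Iberoamericana* 9 (1993).
16. D. Revuz. *Markov Chains*, 2nd ed. North-Holland, 1984.
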